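\documentclass[12pt]{article}
\usepackage{times,amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ga}{\mathbb{G}_\mathrm{a}}
\newcommand{\Gm}{\mathbb{G}_\mathrm{m}}
\renewcommand{\H}{\mathrm{H}}
\renewcommand{\O}{\mathcal{O}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\MFG}{\mathcal{M}_\mathrm{FG}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\MP}{\mathrm{MP}}
\newcommand{\eo}{\mathrm{eo}}
\newcommand{\Eo}{\mathrm{Eo}}
\newcommand{\EO}{\mathrm{EO}}
\newcommand{\HH}{\overline{\mathrm{HH}}}
\newcommand{\Fil}{\mathrm{Fil}}
\DeclareMathOperator{\Spec}{Spec}
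\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Tot}{Tot}

\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\begin{document}

\title{Connective higher real K-theory\\ at all odd primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
For every odd prime~$p$, the Gorbounov-Hopkins-Mahowald Hopf algebroid
of the curves $y^{p-1}=x^p+a_1x^{p-1}+\dots+a_p$ is shown to be
realized by a connective $E_1$ ring spectrum~$\eo_{p-1}$. This ring
spectrum is unique up to equivalence and homotopy commutative. It has
finitely presented cohomology, and it maps to the higher real K-theory
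$\EO_{p-1}$ of Hopkins and Miller. The proof describes the deformations
of the curves, including the singular ones, by means of Dieudonn\'e
crystals, and deduces that the Goerss-Hopkins obstruction groups
vanish.
\end{abstract}

\section*{Introduction}

Real K-theory and topological modular forms have connective versions
whose Adams-Novikov $E_2$ terms are the cohomology of small Hopf
algebroids of geometric origin. At an odd prime~$p$, the first height
at which the Morava stabilizer group contains an element of order~$p$
is $p-1$, and Hopkins and Miller have attached a periodic spectrum
$\EO_{p-1}$ to it, see~\cite{nave} and~\cite{HMS}. Gorbounov, Hopkins,
and Mahowald found a geometric source for that spectrum in the curves
\[
  y^{p-1}=x^p+a_1x^{p-1}+\dots+a_p,
\]
whose formal Jacobians have a one-dimensional summand, see~\cite{GM}.
These curves and the translations of~$x$ form a Hopf algebroid
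$(A,\Gamma)$, which for $p=3$ is that of Weierstrass curves. It has
been expected since then that $(A,\Gamma)$ belongs to a connective ring
spectrum~$\eo_{p-1}$.

Hill~\cite{hill} has computed the cohomology of $(A,\Gamma)$ for $p=5$,
and from it the homotopy groups of the ``putative'' spectrum~$\eo_4$. I
know of no published construction for any $p\geqslant5$, even as a
spectrum, and the general tools do not provide one. Lurie's theorem,
see~\cite{BL}, 8.1.4, needs a $p$-divisible group of constant height,
and the singular curves do not supply it. Behrens and Hopkins~\cite{BH}
have shown that the relevant finite groups occur in the theory of
topological automorphic forms only for $p\leqslant7$. The algebraicity
theorems for chromatic homotopy theory, such as~\cite{pstragowski},
need the prime to be large compared with the square of the height. (At
the prime~$2$ there are connective models of another kind, made from
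Real bordism; see~\cite{carrick} for a recent account.)

Here it will be proven that $\eo_{p-1}$ exists for every odd prime. It
is a connective $p$-complete $E_1$ ring spectrum whose Brown-Peterson
homology is the comodule algebra defined by $(A,\Gamma)$
(Theorem~\ref{thm:existence}). This property determines it up to an
equivalence of $E_1$ ring spectra which is unique up to homotopy
(Theorem~\ref{thm:uniqueness}). The multiplication is homotopy
commutative (Theorem~\ref{thm:commutative}), and the mod~$p$ cohomology
is finitely presented (Corollary~\ref{cor:fp}). Nothing is claimed
about $E_k$ structures for $k\geqslant2$.

The strategy is taken from Szymik's work~\cite{szymik} on K3 surfaces.
He reads off the local structure of a moduli stack from a crystal,
concludes from its smoothness that the obstruction groups of Goerss and
Hopkins~\cite{GH} vanish above a line, and uses the same vanishing to
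control maps. His argument is local, of height one, and uses a lift of
Frobenius to account for the power operations. For associative
structures there are no such operations, and the argument can be run
globally and at all heights at once. The crystals will show that the
moduli stack has a flat cotangent complex, of rank at most $p-1$, over
the stack of formal groups. This confines the obstruction groups to
degrees below $2(p-1)$, while sparseness rules out obstructions in
those degrees. There is one curve with a wild automorphism group, and
it does no harm because the cotangent complex vanishes there.

The role of Hochschild cohomology in such questions goes back to
Robinson~\cite{robinson} and to Hopkins and Miller~\cite{rezk}. The
obstruction theory used below is a variant of the one in~\cite{PV},
phrased in terms of the connective cover of the stack of oriented
formal groups, compare~\cite{gregoric}. The passage to a connective
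spectrum through a gap in the homotopy groups and a small finite
complex is modeled on the case of topological modular forms,
see~\cite{mathew}.

The text is organized as follows. Section~\ref{sec:curves} introduces
the curves and the realization problem, and
Section~\ref{sec:deformations} computes the cotangent complex. The
obstruction theory is set up in Section~\ref{sec:obstruction} and
applied in Section~\ref{sec:applications} to prove existence.
Section~\ref{sec:symmetries} deals with equivalences between
realizations and their consequences.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The Gorbounov-Hopkins-Mahowald curves}\label{sec:curves}

This section describes the moduli stack and its map to the stack of
formal groups. Throughout, $p$ is an odd prime and
\[
  n=p-1.
\]
All stacks, including the stack~$\MFG$ of one-dimensional formal
groups, are taken over $\Spec\ZZ_p$. They are not completed.

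\subsection{The moduli stack}

Let $A=\ZZ_p[a_1,\dots,a_p]$ and $\Gamma=A[r]$, with $|a_i|=2ni$ and
$|r|=2n$. Write
\[
  f(x)=x^p+a_1x^{p-1}+\dots+a_p.
\]
The right unit sends $f(x)$ to $f(x+r)$, and $r$ is primitive. The
associated stack is
\[
  \cW=[\Spec A/(\Ga\rtimes\Gm)],
\]
where $\Gm$ acts with weight half the degree. The grading defines a
line bundle~$\omega$ such that
$\H^s(\cW,\omega^t)=\Ext^{s,2t}_\Gamma(A,A)$.

Set $\bar A=A/(a_p)$. Marking a root of~$f$ gives a finite flat map
\[
  \pi\colon\cW_1=[\Spec\bar A/\Gm]\longrightarrow\cW
\]
of degree~$p$. The vector bundle $N=\pi_*\O$ is the comodule
$A[r]/(f(r))$, which is isomorphic to the subcomodule of~$\Gamma$
spanned by $1,r,\dots,r^n$. Since $1,\dots,n$ are units, there are
exact sequences
\begin{equation}\label{eq:four}
  0\to\omega^{t+pn}\to N\otimes\omega^{t+pn}
  \xrightarrow{\ \d/\d r\ }N\otimes\omega^{t+n^2}\to\omega^t\to0,
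\end{equation}
where the last map takes the coefficient of~$r^n$.

Let $\cM\subset\cW$ be the open substack where $f$ has at least two
distinct roots. Its complement has codimension $n\geqslant2$, so that a
flat quasi-coherent sheaf on~$\cW$ has the same sections over~$\cM$ as
over~$\cW$. The preimage $\cM_1$ of~$\cM$ in~$\cW_1$ is the weighted
projective stack with weights $n,2n,\dots,n^2$. Therefore
\begin{equation}\label{eq:N}
  \begin{aligned}
    \H^0(\cM,N\otimes\omega^t)&=\bar A_{2t}&&\text{for all }t,\\
    \H^s(\cM,N\otimes\omega^t)&=0&&\text{for }s>0\text{ and }t\geqslant0.
  \end{aligned}
\end{equation}
Let $\xi$ be the closed point of~$\cM$ given by $f=x^p-x$ over~$\FF_p$.

\begin{lemma}\label{lem:stack}
  The stack~$\cM$ is a smooth proper Deligne-Mumford stack of relative
  dimension $n-1$. It is tame away from~$\xi$, and the geometric
  automorphism group of~$\xi$ is $G_0=\ZZ/p\rtimes\ZZ/n^2$. There are
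  sections $g_1,\dots,g_n$ of a positive power of~$\omega$ without
  common zeros on~$\cM$, and each $\{g_i\neq0\}$ is the preimage of an
  affine open subset of the coarse moduli space.
\end{lemma}

\begin{proof}
  Smoothness and the dimension are clear. In characteristic zero, the
  stabilizer of a polynomial with two distinct roots is finite. In
  characteristic~$p$, let $i$ be minimal with $a_i\neq0$. Then
  $i\leqslant n$, and $a_i$ is invariant under translations. Hence the
  stabilizer maps to the subgroup $\mu_{ni}$ of~$\Gm$, which has order
  prime to~$p$. The kernel consists of the~$r$ with $f(x+r)=f(x)$, and
  it is \'etale because $f'\neq0$. If it contains some $r\neq0$, then
  $f=x^p-r^nx+f(0)$, which is geometrically equivalent to $x^p-x$. The
  stabilizer of $x^p-x$ is $\FF_p\rtimes\mu_{n^2}$.

  The proper stack $\cM_1$ is a finite flat cover of~$\cM$, so $\cM$ is
  proper. A power of~$\omega$ descends to the coarse space, and it is
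  ample there because it is ample on the coarse space of~$\cM_1$. The
  special fiber has dimension $n-1$, so that $n$ suitable sections of a
  high power have no common zero on it. They lift, and the lifts have
  no common zero by properness.
\end{proof}

\subsection{The formal group}

Let $C$ be the projective plane curve $y^n=f(x)$ over~$A$. Its fibers
are geometrically integral, with one smooth point at infinity. The
formal Picard group of~$C$ is smooth, and its invariant differentials
are the sections of the dualizing sheaf. These have the basis
\[
  x^i\,\d x/y^j,\qquad 0\leqslant i<j\leqslant n-1.
\]
The group~$\mu_n$ acts on~$y$, and its characters take values
in~$\ZZ_p$. Hence the formal Picard group splits into eigensummands.
Let $\chi$ be the character of $\eta=\d x/y$. The corresponding
summand~$\hat C$ is one-dimensional, with invariant
differential~$\eta$. This is the formal group of~\cite{GM}. It defines
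a map
\[
  \varphi\colon\cW\longrightarrow\MFG,
\]
and $\omega$ is the pullback of the line bundle of invariant
differentials, which will also be denoted by~$\omega$. A homogeneous
$p$-typical coordinate on~$\hat C$ gives a map of Hopf algebroids
$(\BP_*,\BP_*\BP)\to(A,\Gamma)$. We fix one, and write $v_i$ also for
the images of the Hazewinkel generators.

For a $p$-local spectrum~$Y$ with even cells, let $\cF(Y)$ be the flat
sheaf on~$\MFG$ defined by $\ZZ_p\otimes\BP_*Y$. Let $X$ be the
$2n^2$-skeleton of Ravenel's spectrum $T(1)$. It has one cell in each
of the dimensions $0,2n,\dots,2n^2$, and $\BP_*X$ is the subcomodule of
$\BP_*\BP$ spanned by $1,t_1,\dots,t_1^n$, see~\cite{ravenel}, 6.5.

\begin{lemma}\label{lem:affine}
  There is a unit $c$ of~$\ZZ_p$ such that $v_1=ca_1$ and $t_1$ maps to
  $cr$. The map~$\varphi$ is affine, and $\varphi^*\cF(X)\cong N$.
\end{lemma}

\begin{proof}
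  For reasons of degree, $v_1=ca_1$ for some~$c$. On a smooth curve in
  characteristic~$p$, the Cartier operator sends $\eta=f\,\d x/y^p$ to
  $a_1^{1/p}\eta$. So the Hasse invariant is~$a_1$, and $c$ is a unit.
  Comparing $\eta_R(v_1)=v_1+pt_1$ with $\eta_R(a_1)=a_1+pr$ gives the
  image of~$t_1$, and this identifies $\varphi^*\cF(X)$. The pullback
  of~$\cW$ to $\Spec(\ZZ_p\otimes\BP_*)$ is the quotient of
  $\Spec A[t_1,t_2,\dots]$ by an action of~$\Ga$ which translates~$t_1$
  by a unit multiple of~$r$. The locus $t_1=0$ is a slice, so that the
  quotient is affine.
\end{proof}

Let $B_*$ be the $\BP_*\BP$-comodule algebra corresponding to
$\varphi_*\O$. Thus
\[
  B_*=(A\otimes_{\BP_*}\BP_*\BP)^{\Ga}
  =\bigoplus_t\H^0(\cW,\varphi^*\cF(\BP)\otimes\omega^t).
\]
As a graded ring it is isomorphic to $A[t_2,t_3,\dots]$. Since
$\varphi$ is affine, we have
\begin{equation}\label{eq:change}
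  \Ext_{\BP_*\BP}(\BP_*,B_*)\cong\Ext_\Gamma(A,A).
\end{equation}

\begin{definition}
  A {\it realization} of $(A,\Gamma)$ is a connective $p$-complete
  $E_1$ ring spectrum~$Q$ together with an isomorphism
  $\BP_*Q\cong B_*$ of comodule algebras.
\end{definition}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Deformations of the curves}\label{sec:deformations}

We will now compare the deformations of a curve with those of its
formal group. The outcome is Proposition~\ref{prop:cotangent}, which is
the geometric input for the obstruction theory.

\subsection{Crystals and the height strata}

A singular curve will be deformed only in directions which preserve the
multiplicities of the roots. In these directions the crystal of the
normalization is available, and they turn out to be enough.

\begin{proposition}\label{prop:strata}
  Let $k$ be an algebraically closed field of characteristic~$p$, and
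  let $f$ be a $k$-point of $\Spec A$ with at least two distinct roots.
  Then the height~$h$ of~$\hat C$ at~$f$ is at most~$n$, and
  $\d v_1,\dots,\d v_h$ are linearly independent at~$f$.
\end{proposition}

\begin{proof}
  Contraction with the Euler field $\sum ia_i\,\partial/\partial a_i$
  sends $\d v_j$ to~$v_j$ modulo~$p$. At~$f$ this is zero for $j<h$ and
  non-zero for $j=h$. It therefore suffices to bound~$h$ and to treat
  $\d v_1,\dots,\d v_{h-1}$.

  Write $f=\prod_{i=1}^m(x-e_i)^{k_i}$ with distinct~$e_i$. If $m=2$,
  then $a_1=k_1(e_2-e_1)\neq0$, so $h=1$ and we are done. Otherwise all
  $k_i$ are less than~$n$. Let $T$ be the space of $m$-tuples of
  distinct points of the affine line over~$k$. It maps to $\Spec A$ by
  the same product formula. The normalization~$\tilde C$ of the
  resulting family~$C_T$ is a tame $\mu_n$-cover of the projective line
  with $m+1$ disjoint branch sections, and so it is smooth over~$T$.

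  At a point over~$e_i$ with ramification index~$e$, the form~$\eta$
  has order $e(1-k_i/n)-1>-1$. Thus $\eta$ is regular on~$\tilde C$.
  Regular forms on~$\tilde C$ inject into the sections of the dualizing
  sheaf of~$C_T$, so $\eta$ spans their $\chi$-part. It follows that
  pullback of line bundles identifies $\hat C$ with the $\chi$-summand
  of the formal Jacobian of~$\tilde C$. The latter is the formal part
  of a one-dimensional $p$-divisible group~$\mathbf G$, the
  $\chi$-summand of the $p$-divisible group of the Jacobian. Its
  Dieudonn\'e crystal is $\H^1_{\mathrm{dR}}(\tilde C)_\chi$. This has
  rank $m-1$, since $\chi$ is non-trivial on all $m+1$ inertia groups.
  In particular, $h\leqslant m-1\leqslant n$.

  From now on, let $\tilde C$ and $\mathbf G$ denote the fibers at~$f$.
  By crystalline deformation theory~\cite{messing}, the first order
  deformations of~$\mathbf G$ are the first order lifts of the Hodge
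  line in its crystal, and the family over~$T$ is classified by the
  Kodaira-Spencer map
  \[
    \mathrm T_fT\longrightarrow
    \H^1(\tilde C,\mathcal T_{\tilde C})^{\mu_n}\longrightarrow
    \Hom\big(k\eta,\H^1(\tilde C,\O)_\chi\big).
  \]
  The first arrow is surjective, because all equivariant deformations
  of a tame cover arise by moving its branch points. The second is dual
  to the multiplication
  \[
    \eta\cdot\colon\H^0(\tilde C,\Omega)_{\chi^{-1}}\longrightarrow
    \H^0(\tilde C,\Omega^{\otimes2})^{\mu_n},
  \]
  which is injective. So every first order deformation of~$\mathbf G$
  occurs in~$T$. As $\mathbf G$ is the product of its formal and
  \'etale parts, every first order deformation of the formal part
  occurs as well. The functions $v_1,\dots,v_{h-1}$ are coordinates on
  the space of these, see~\cite{LT}. Their differentials are therefore
  independent on~$T$, and hence on $\Spec A$.
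\end{proof}

\subsection{The wild point}\label{sec:wild}

Since $\varphi$ is representable, $G_0$ acts faithfully on the formal
group at~$\xi$. An automorphism of order~$p$ forces $n$ to divide the
height, so the height is~$n$. The group~$G_0$ is then a maximal finite
subgroup of the Morava stabilizer group, unique up to conjugacy,
see~\cite{hewett} and~\cite{HMS}, Section~2. All of its elements are
defined over $\FF_{p^n}$. Set
$G=G_0\rtimes\mathrm{Gal}(\FF_{p^n}/\FF_p)$.

Let $E$ be the Lubin-Tate spectrum of $\hat C_\xi$ over $\FF_{p^n}$,
with its action of~$G$ by $E_\infty$ maps~\cite{GH}, and set
$\EO_{p-1}=E^{\mathrm hG}$. By Proposition~\ref{prop:strata} and a
dimension count, the completed local ring of~$\cM$ at the
$\FF_{p^n}$-point~$\xi$ is $E_0=\pi_0E$. This gives a flat map
\begin{equation}\label{eq:local}
  [\Spec E_0/G]\longrightarrow\cM,
\end{equation}
the pullback of the completion of the coarse space at~$\xi$.

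\begin{theorem}{\upshape(Hopkins-Miller, see \cite{nave}, Section~2,
  and \cite{HMS}, Section~2)}\label{thm:HM}
  Modulo transfers, which are permanent cycles, the $E_2$ term of the
  homotopy fixed point spectral sequence for $\EO_{p-1}$ is
  $\FF_p[\alpha,\beta,\Delta^{\pm1}]/(\alpha^2)$, with bidegrees
  $|\alpha|=(1,2n)$, $|\beta|=(2,2pn)$, and $|\Delta|=(0,2pn^2)$. The
  classes $\alpha$, $\beta$, and $\Delta^{\pm p}$ are permanent cycles.
  Up to units, the differentials are generated by
  \[
    d_{2n+1}(\Delta)=\alpha\beta^n\quad\text{and}\quad
    d_{2n^2+1}(\alpha\Delta^n)=\beta^{n^2+1}.
  \]
\end{theorem}

The references use the Honda formal group. This makes no difference for
the next statement, which can be checked after extending scalars to the
Witt vectors of~$\bar\FF_p$.

\begin{corollary}\label{cor:HM}
  The edge map $\pi_m\EO_{p-1}\to\H^0(G,\pi_mE)$ is bijective for
  $-2n^2\leqslant m\leqslant0$.
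\end{corollary}

\begin{proof}
  In these degrees the zero line is spanned by transfers and~$1$, and
  these are permanent cycles. The survivors in positive filtration are
  the $\beta^j\Delta^{pk}$ with $1\leqslant j\leqslant n^2$, and the
  $\alpha\beta^j\Delta^k$ with $0\leqslant j<n$ and $k\not\equiv-1$
  modulo~$p$. Their stems are positive if $k\geqslant0$, and less than
  $-2pn^2$ otherwise.
\end{proof}

\subsection{The relative cotangent complex}

Let $\cL$ be the cotangent complex of $\cM$ over~$\MFG$. It is
connective, since the map is representable.

\begin{proposition}\label{prop:cotangent}
  The complex~$\cL$ is a flat, countably generated sheaf in degree
  zero. Its fiber at a point of height~$h$ has dimension $n-h$, where
  $h=0$ in characteristic zero. In particular, the fiber at~$\xi$
  vanishes, and $\Lambda^j\cL=0$ for $j>n$. The central subgroup
  $\mu_n\subset\Gm$ acts trivially on~$\cL$.
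\end{proposition}

\begin{proof}
  Let $L$ be the cotangent complex of $[\Spec A/\Gm]$ over~$\MFG$. It
  can be computed from the flat base change
  $\eta_R\colon\ZZ_p\otimes\BP_*\to A[t_1,t_2,\dots]$ by restricting to
  the section $t=0$. This gives the complex of graded modules
  \begin{equation}\label{eq:complex}
    A\{\d v_1,\d v_2,\dots\}\longrightarrow
    A\{\d a_1,\dots,\d a_p\}\oplus A\{\d t_1,\d t_2,\dots\},
  \end{equation}
  where $\d v_i$ is sent to $\d\eta_R(v_i)|_{t=0}$. Over~$\cM$, the
  pullback of~$\cL$ is the fiber of a map $L\to A\{\d r\}$. All these
  modules are countably generated and concentrated in degrees divisible
  by~$2n$. This proves the claims about generation and about~$\mu_n$.

  Consider a geometric point of characteristic zero. The image of
  $\d v_i$ is $p\,\d t_i$ plus a combination of the $\d a_l$ and of the
  $\d t_l$ with $l<i$. So \eqref{eq:complex} is injective there, with
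  cokernel of dimension~$p$.

  At a point of characteristic~$p$ and height~$h$, we use the
  invariance of the ideals $I_i=(p,v_1,\dots,v_{i-1})$ and the
  congruences
  \[
    \eta_R(v_{h+j})\equiv v_{h+j}+v_ht_j^{p^h}-v_h^{p^j}t_j
    \quad\text{modulo }(I_h,t_1,\dots,t_{j-1}),
  \]
  see~\cite{ravenel}, 4.3. For $i\leqslant h$, the image of $\d v_i$ is
  the differential of the function~$v_i$ on $\Spec A$. The image of
  $\d v_{h+j}$ is $-v_h^{p^j}\d t_j$ plus a combination of the $\d a_l$
  and of the $\d t_l$ with $l<j$. By Proposition~\ref{prop:strata}, the
  map is again injective, now with cokernel of dimension $p-h$.

  Since $\cL$ is connective, all of its derived fibers are therefore
  concentrated in degree zero, of dimension $p-h-1=n-h$. Over a
  Noetherian ring, a connective complex with this property is a flat
  module. Indeed, by Noetherian induction on the prime
  ideal~$\mathfrak p$, each higher Tor group with the quotient
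  by~$\mathfrak p$ is torsion-free over that quotient, and hence embeds
  in the Tor group with the residue field. Finally, for $j>n$ the sheaf
  $\Lambda^j\cL$ is flat with vanishing fibers, and so it is zero.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Obstruction theory for associative algebras}
\label{sec:obstruction}

This section contains the version of the theory of~\cite{GH}
and~\cite{PV} that will be needed. Our input will be a complex of
sheaves rather than a single comodule, and for that reason proofs are
included.

\subsection{Deformations of algebras}

Let $\mathrm S_p$ be the $p$-complete sphere, and let $\MP$ be the
periodic complex cobordism spectrum with its $E_\infty$ structure as a
Thom spectrum. Consider the cosimplicial $E_\infty$ rings
\[
  T^\bullet=\mathrm S_p\otimes\MP^{\otimes(\bullet+1)},\qquad
  R^\bullet=\tau_{\geqslant0}T^\bullet,\qquad
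  R_t^\bullet=\tau_{\leqslant2t}R^\bullet.
\]
The cofaces are flat, $\pi_0T^\bullet$ presents~$\MFG$, and
$\pi_{2t}T^\bullet$ is~$\omega^t$. Modules over cosimplicial rings are
understood to be cartesian. Thus the modules over $R_0^\bullet$ form
the $\infty$-category~$\cD$ of quasi-coherent complexes on~$\MFG$. An
{\it algebra} will be an $E_1$ algebra whose underlying module is
bounded below.

\begin{definition}
  A {\it deformation} of an algebra~$\cA$ in~$\cD$ is an algebra
  $\tilde\cA$ over~$R^\bullet$ with an equivalence
  $\tilde\cA\otimes_RR_0\simeq\cA$.
\end{definition}

For an $\cA$-bimodule~$\cG$, let $\Der(\cA,\cG)$ be the space of
algebra sections of $\cA\oplus\cG\to\cA$, and set
$\D^s(\cA,\cG)=\pi_0\Der(\cA,\Sigma^s\cG)$.

\begin{proposition}\label{prop:obstruction}
  {\upshape(a)} If $\D^{2t+2}(\cA,\cA\otimes\omega^t)=0$ for all
  $t\geqslant1$, then $\cA$ has a deformation.

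  {\upshape(b)} Let $u\colon\cA'\to\cA$ be a map of algebras, and let
  deformations of both be given. The space of maps
  $\tilde\cA'\to\tilde\cA$ which lift~$u$ is the limit of a tower that
  starts with a point. The obstruction to lifting a point to stage~$t$
  lies in $\D^{2t+1}(\cA',\cA\otimes\omega^t)$. If it vanishes, the
  $i$-th homotopy group of the space of such lifts is
  $\D^{2t-i}(\cA',\cA\otimes\omega^t)$.
\end{proposition}

\begin{proof}
  Postnikov stages are square zero extensions (\cite{HA}, 7.4.1.28), so
  there are pullbacks
  \begin{equation}\label{eq:postnikov}
    R_t\simeq R_{t-1}\times_{R_0\oplus\Sigma^{2t+1}\omega^t}R_0
  \end{equation}
  of cosimplicial $E_\infty$ rings. Passing to bounded below modules
  preserves pullbacks of connective rings along maps which are
  surjective on~$\pi_0$, and it preserves limits of Postnikov towers
  (\cite{SAG}, 16.2.0.2 and 19.2.1.5; lower bounds are detected
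  over~$\pi_0$). Both facts carry over to cartesian modules and to
  algebras, because these constructions commute with limits of
  symmetric monoidal $\infty$-categories.

  For $J=\Sigma^m\omega^t$ with $m\geqslant1$, let $\Def(J)$ be the
  space of algebras over $R_0\oplus J$ with an identification of their
  reduction with~$\cA$. Its base point is $\cA\otimes(R_0\oplus J)$. An
  endomorphism of this algebra which reduces to the identity is an
  equivalence, and so $\Omega\Def(J)\simeq\Der(\cA,\cA\otimes J)$. On
  the other hand, $R_0\oplus J$ is the pullback of two copies of~$R_0$
  over $R_0\oplus\Sigma J$. This gives
  \[
    \Def(J)\simeq\Omega\Def(\Sigma J)\simeq\Der(\cA,\cA\otimes\Sigma J).
  \]
  A lift of~$\cA$ to $R_{t-1}$ determines a point of
  $\Def(\Sigma^{2t+1}\omega^t)$. By~\eqref{eq:postnikov}, it extends
  to~$R_t$ if that point lies in the base component. The set of
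  components is $\D^{2t+2}(\cA,\cA\otimes\omega^t)$, and (a) follows by
  passing to the limit.

  For (b), write $\tilde\cA$ as the limit of the
  $\tilde\cA\otimes_RR_t$ and tensor it with~\eqref{eq:postnikov}. A
  lift of~$u$ to stage $t-1$ then determines a point of
  $\Der(\cA',\Sigma^{2t+1}\cA\otimes\omega^t)$, and the lifts to
  stage~$t$ are the paths from this point to zero.
\end{proof}

\subsection{A description of the obstruction groups}

Let $\psi\colon\cY\to\MFG$ be a quasi-affine map, and let
$\cA=\mathrm R\psi_*\O$. This is a bounded commutative algebra, and its
modules are the quasi-coherent complexes on~$\cY$. The module
$\cA\otimes_{\cA\otimes\cA}\cA$ corresponds to the sheaf of Hochschild
complexes of~$\cY$ over~$\MFG$, as one sees on affine open subsets
after base change to $\pi_0T^k$. Let $\HH(\cY)$ be the quotient of that
sheaf by~$\O$.

\begin{proposition}\label{prop:hochschild}
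  For every quasi-coherent complex~$\cG$ on~$\cY$, we have
  \[
    \D^s(\cA,\mathrm R\psi_*\cG)\cong\Ext^{s+1}_\cY(\HH(\cY),\cG).
  \]
  If the cotangent complex of~$\psi$ is a flat sheaf, then the homology
  sheaf of $\HH(\cY)$ in degree $j\geqslant1$ is its $j$-th exterior
  power, and the others vanish.
\end{proposition}

\begin{proof}
  Derivations are corepresented by the bimodule~$I$ which is the fiber
  of $\cA\otimes\cA\to\cA$ (\cite{HA}, 7.3.5.1). Since
  $\mathrm R\psi_*\cG$ is an $\cA$-module, we may replace~$I$ by the
  $\cA$-module $\cA\otimes_{\cA\otimes\cA}I$, and this corresponds to
  $\Sigma^{-1}\HH(\cY)$. The second statement follows from the natural
  Hochschild-Kostant-Rosenberg filtration, whose quotients are the
  shifted derived exterior powers of the cotangent complex
  (\cite{BMS}, 2.2).
\end{proof}

\subsection{From deformations to ring spectra}\label{sec:spectra}

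Let $\tilde\cA$ be a deformation of an algebra~$\cA$ without homology
in positive degrees. For a spectrum~$Y$ with even cells, set
\begin{align*}
  \Phi(Y)&=\Tot\big(\tilde\cA\otimes_R(T^\bullet\otimes Y)\big),\\
  \Fil^t(Y)&=\Tot\big(\tilde\cA\otimes_R
  \tau_{\geqslant2t}(T^\bullet\otimes Y)\big).
\end{align*}
These constructions are lax monoidal. In particular,
$\Phi=\Phi(\mathrm S^0)$ is an $E_1$ ring spectrum, and there is a map
$\Phi\otimes Y\to\Phi(Y)$, which is an equivalence for finite~$Y$. We
have
\begin{equation}\label{eq:graded}
  \Fil^t(Y)/\Fil^{t+1}(Y)\simeq
  \Sigma^{2t}\mathrm R\Gamma(\MFG,\cA\otimes\cF(Y)\otimes\omega^t).
\end{equation}
The limit of the $\Fil^t(Y)$ is zero, because this holds in each
cosimplicial degree by connectivity. The cofiber of
$\Fil^t(Y)\to\Phi(Y)$ has no homotopy above degree $2t-2$, again
because this holds in each cosimplicial degree. We obtain natural and
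multiplicative {\it edge maps}
\[
  \pi_{2t}(\Phi\otimes Y)\longrightarrow
  \pi_{2t}\Phi(Y)\cong\pi_{2t}\Fil^t(Y)\longrightarrow
  \H^0(\MFG,\cA\otimes\cF(Y)\otimes\omega^t).
\]

Conversely, let $Q$ be a $p$-complete $E_1$ ring spectrum with even
Brown-Peterson homology. It is an $\mathrm S_p$-algebra, and
\[
  \tilde\cA_Q=\tau_{\geqslant0}(Q\otimes\MP^{\otimes(\bullet+1)})
\]
is a deformation of the sheaf of algebras~$\cA_Q$ defined by $\BP_*Q$.
There is a natural $E_1$ map from~$Q$ to the associated ring spectrum,
and its composite with the edge map for $Y=\BP$ is the identity of
$\BP_*Q$. For $Q=E$, the sheaf~$\cA_E$ is the direct image of the
structure sheaf of $\Spec E_0$. In this case \eqref{eq:graded} shows
that the natural map $\tau_{\geqslant2t}E\to\Fil^t(\mathrm S^0)$ is an
equivalence.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Applications to connective higher real K-theory}
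\label{sec:applications}

From now on, $\cA$ denotes the derived direct image of~$\O_\cM$ under
the quasi-affine map $\cM\to\MFG$, and $\cA_\cW=\varphi_*\O_\cW$.
Restriction gives maps $\cA_\cW\to\cA\to\cA_E$. We will deform~$\cA$,
and then show that the connective cover of the resulting ring spectrum
realizes $(A,\Gamma)$.

\subsection{Vanishing of the obstruction groups}

The stack~$\cM$ has infinite cohomological dimension because of~$\xi$.
The following lemma shows that this does not affect sheaves whose fiber
at~$\xi$ is zero.

\begin{lemma}\label{lem:ext}
  Let $\cG$ be a flat, countably generated quasi-coherent sheaf
  on~$\cM$ whose fiber at~$\xi$ vanishes. Then
  $\Ext^i_\cM(\cG,\omega^t)=0$ for all $i>n$ and all~$t$.
\end{lemma}

\begin{proof}
  Let $g$ be a non-empty product of some of the $g_1,\dots,g_n$ from
  Lemma~\ref{lem:stack}, and let $U=\{g\neq0\}$. By the \v Cech spectral
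  sequence, it suffices to show that
  \[
    K=\RHom_U(\cG,\omega^t)
  \]
  has no cohomology in degrees $i\geqslant2$. This is a complex of
  modules over the Noetherian ring~$\O(U)$.

  The preimage of~$U$ in~$\cM_1$ is $[\Spec\bar A[g^{-1}]/\Gm]$. A
  countably generated flat graded module over $\bar A[g^{-1}]$ is a
  sequential colimit of finite free ones, and therefore it has
  projective dimension at most one. By adjunction,
  \begin{equation}\label{eq:induced}
    \Ext^i_U(\cG,N\otimes\omega^t)=0\quad\text{for }i\geqslant2.
  \end{equation}
  Let $\mathfrak a\subset\O(U)$ be the annihilator of the class of the
  extension $\O\to N\to N/\O$ of vector bundles on~$U$. Since $U$ is
  tame away from~$\xi$ and has an affine coarse space, $\mathfrak a$
  has no zero other than~$\xi$. For $a$ in~$\mathfrak a$,
  multiplication by~$a$ on~$\O$ factors through~$N$.
  By~\eqref{eq:induced}, the ideal~$\mathfrak a$ annihilates $\H^i(K)$
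  for $i\geqslant2$. Hence $\tau^{\geqslant2}K$ is derived
  $\mathfrak a$-complete.

  Let $P$ be the Koszul complex on generators of~$\mathfrak a$. The
  cohomology sheaves of $\omega^t\otimes P$ are coherent and supported
  at~$\xi$, so they are finite extensions of sheaves on the residual
  gerbe of~$\xi$. The derived restriction of~$\cG$ to that gerbe is
  zero. Therefore $K\otimes P=\RHom_U(\cG,\omega^t\otimes P)=0$, and
  the derived $\mathfrak a$-completion of~$K$ vanishes. It follows that
  \[
    \tau^{\geqslant2}K\simeq
    \Sigma\,(\tau^{\leqslant1}K)^\wedge_{\mathfrak a}.
  \]
  Derived completion is right exact, so the right hand side lies in
  cohomological degrees at most zero. Both sides must then vanish.
\end{proof}

\begin{proposition}\label{prop:vanishing}
  The groups $\D^s(\cA,\cA\otimes\omega^t)$ and
  $\D^s(\cA_\cW,\cA\otimes\omega^t)$ vanish if $s\geqslant2n$ or if $n$
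  does not divide~$t$. In particular, they vanish for
  $s\geqslant2t\geqslant2$. The groups
  $\D^s(\cA,\cA_E\otimes\omega^t)$ vanish for all $s$ and~$t$.
\end{proposition}

\begin{proof}
  By Proposition~\ref{prop:hochschild}, and since $\HH(\cW)$ restricts
  to $\HH(\cM)$, the first two groups are both isomorphic to
  $\Ext^{s+1}_\cM(\HH(\cM),\omega^t)$. By
  Proposition~\ref{prop:cotangent}, this has a finite filtration by
  subquotients of the groups
  \[
    \Ext_\cM^{s+1-j}(\Lambda^j\cL,\omega^t),
    \qquad1\leqslant j\leqslant n.
  \]
  If $s\geqslant2n$, then $s+1-j>n$, and Lemma~\ref{lem:ext} applies.
  If $n$ does not divide~$t$, the central subgroup~$\mu_n$ acts on the
  two arguments by different characters.

  In the same way, the third group is built from $\Ext$ groups
  over~$E_0$ from the pullback of~$\Lambda^j\cL$ to $\pi_{2t}E$. These
  vanish, because the source is flat with zero fiber at the maximal
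  ideal, and the target is complete.
\end{proof}

By Proposition~\ref{prop:obstruction}(a), the algebra~$\cA$ has a
deformation~$\tilde\cA$. We fix one, write $\Eo$ for the associated
$E_1$ ring spectrum, and use $\Fil^t$ for its filtration.

By Proposition~\ref{prop:obstruction}(b), the space of lifts
$\tilde\cA\to\tilde\cA_E$ of $\cA\to\cA_E$ is contractible. The map
$\cA\to\cA_E$ is $G$-invariant by~\eqref{eq:local}. So $G$ acts on this
contractible space, and there is a $G$-invariant lift. It yields an
$E_1$ map
\begin{equation}\label{eq:toEO}
  \Eo\longrightarrow\EO_{p-1}
\end{equation}
and compatible maps
$\Fil^t(\mathrm S^0)\to(\tau_{\geqslant2t}E)^{\mathrm hG}$. On the
quotients~\eqref{eq:graded}, these induce the restriction maps
\begin{equation}\label{eq:restriction}
  \H^s(\cM,\omega^t)\longrightarrow\H^s(G,\pi_{2t}E).
\end{equation}

\subsection{A gap in the homotopy groups}

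Connective covers do not in general commute with smash products. They
will do so for the complex~$X$, because $\Eo$ has no homotopy in a
sufficiently long range below zero.

\begin{lemma}\label{lem:restriction}
  For $t\geqslant-n^2$, the map~\eqref{eq:restriction} is injective if
  $s=0$ and bijective if $s\geqslant1$.
\end{lemma}

\begin{proof}
  Injectivity holds because $\cM$ is integral and \eqref{eq:local} is
  flat.

  Assume first that $s\geqslant n$. The higher direct images of
  $\omega^t$ on the coarse space are coherent and supported at~$\xi$.
  By flat base change, their stalks are the groups
  $\H^s(G,\pi_{2t}E)$. The coarse space is covered by $n$ affine open
  subsets, so it has no cohomology in degrees $n$ and above. The Leray
  spectral sequence now shows that \eqref{eq:restriction} is bijective.

  For $t\geqslant-n^2$, the two middle terms of~\eqref{eq:four} have no
  higher cohomology on~$\cM$, by~\eqref{eq:N}. They have none on
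  $[\Spec E_0/G]$ either, since the pullback of~$\cM_1$ to that stack
  is tame with an affine coarse space. For $s\geqslant1$, the
  connecting maps therefore identify the map~\eqref{eq:restriction} for
  $(s,t)$ with the one for $(s+2,t+pn)$. Iteration reduces the claim to
  the first case.
\end{proof}

\begin{proposition}\label{prop:gap}
  We have $\pi_m\Eo=0$ for $-2n^2\leqslant m<0$.
\end{proposition}

\begin{proof}
  Let $Z^t$ be the cofiber of
  $\Fil^t(\mathrm S^0)\to(\tau_{\geqslant2t}E)^{\mathrm hG}$. The limit
  of the $Z^t$ is zero. For $t\geqslant-n^2$,
  Lemma~\ref{lem:restriction} shows that $Z^t/Z^{t+1}$ has homotopy
  only in degree~$2t$, where it is
  \[
    \H^0(G,\pi_{2t}E)/\H^0(\cM,\omega^t).
  \]
  So these are the homotopy groups of $Z=Z^{-n^2}$. In degrees
  $m\geqslant-2n^2$, the cofiber sequence defining~$Z$ gives an exact
  sequence
  \[
    \pi_{m+1}\EO_{p-1}\to\pi_{m+1}Z\to\pi_m\Eo
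    \to\pi_m\EO_{p-1}\to\pi_mZ.
  \]
  The outer maps are edge maps followed by projections. By
  Corollary~\ref{cor:HM}, the map $\pi_m\EO_{p-1}\to\pi_mZ$ is
  surjective for $-2n^2\leqslant m\leqslant0$. It is also injective for
  $-2n^2\leqslant m<0$, because $\H^0(\cM,\omega^t)\subset\bar A_{2t}$
  vanishes for $t<0$. The claim follows.
\end{proof}

\subsection{Existence of a realization}

We define $\eo_{p-1}=\tau_{\geqslant0}\Eo$, and abbreviate it to~$\eo$
in proofs.

\begin{theorem}\label{thm:existence}
  For every odd prime~$p$, the $E_1$ ring spectrum $\eo_{p-1}$ is a
  realization of $(A,\Gamma)$. In particular, the $E_2$ term of its
  Adams-Novikov spectral sequence is $\Ext_\Gamma(A,A)$. There is a map
  $\eo_{p-1}\to\EO_{p-1}$ of $E_1$ ring spectra, and
  \[
    \pi_*(\eo_{p-1}\otimes X)\cong\ZZ_p[a_1,\dots,a_{p-1}].
  \]
\end{theorem}

\begin{proof}
  The cohomology groups of the sheaves $\omega^t$ on the proper
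  stack~$\cM$ are finitely generated over~$\ZZ_p$. Hence
  $\Fil^0(\mathrm S^0)$ is a limit of $p$-complete spectra, and its
  connective cover~$\eo$ is $p$-complete. The map to $\EO_{p-1}$ comes
  from~\eqref{eq:toEO}.

  By Lemma~\ref{lem:affine}, \eqref{eq:N}, and~\eqref{eq:graded}, the
  edge maps identify the homotopy groups of $\Eo\otimes X$ in
  non-negative degrees with~$\bar A$. By Proposition~\ref{prop:gap},
  the cofiber of $\eo\to\Eo$ has homotopy only in degrees below
  $-2n^2$. Since $X$ has dimension~$2n^2$, the smash product of that
  cofiber with~$X$ has homotopy only in negative degrees. As
  $\eo\otimes X$ is connective, we obtain
  $\pi_*(\eo\otimes X)\cong\bar A$.

  Flat sheaves have the same sections over $\cM$ and~$\cW$. For every
  $Y$ with even cells, the edge maps thus take the form
  \[
    e_Y\colon\pi_{2t}(\eo\otimes Y)\longrightarrow
    \H^0(\cW,\varphi^*\cF(Y)\otimes\omega^t).
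  \]
  Call $Y$ good if $e_Y$ is bijective for all~$t$ and the odd homotopy
  groups of $\eo\otimes Y$ vanish. We have just seen that $X$ is good.
  The functor $\H^0(\cW,N\otimes-)$ is exact, since it is computed
  on~$\cW_1$. By induction on the number of cells and the five lemma,
  $X\otimes Y$ is good for all finite~$Y$ with even cells. Both sides
  of~$e_Y$ commute with the colimit over the skeleta of~$\BP$, so
  $X\otimes\BP$ is good. Finally, $\BP$ is a retract of $X\otimes\BP$,
  and so it is good.

  This says that $e_\BP\colon\BP_*\eo\to B_*$ is bijective. It is a map
  of algebras since the edge maps are multiplicative. It is a map of
  comodules by naturality with respect to the two unit maps
  $\BP\to\BP\otimes\BP$. The $E_2$ term is given by~\eqref{eq:change}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Symmetries and further properties}\label{sec:symmetries}

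The range in Proposition~\ref{prop:vanishing} is two degrees better
than what was needed for existence. In this section, these two degrees
are used to classify the equivalences between realizations.

\subsection{Uniqueness}

\begin{theorem}\label{thm:uniqueness}
  Between any two realizations of $(A,\Gamma)$ there is an equivalence
  of $E_1$ ring spectra which induces the identity of~$B_*$. It is
  unique up to homotopy.
\end{theorem}

\begin{proof}
  Let $Q$ be a realization. Then $\tilde\cA_Q$ is a deformation
  of~$\cA_\cW$. Consider the tower from
  Proposition~\ref{prop:obstruction}(b) for the lifts
  $\tilde\cA_Q\to\tilde\cA$ of $\cA_\cW\to\cA$. By
  Proposition~\ref{prop:vanishing}, its maps have non-empty connected
  fibers, and the connectivity of the fibers tends to infinity. So the
  space of lifts is non-empty and connected.

  A lift~$\iota$ induces an $E_1$ map $c\colon Q\to\Eo$, which factors
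  through~$\eo$ because $Q$ is connective. By naturality of the edge
  maps, $Q\to\eo$ induces the identity of~$B_*$. A Brown-Peterson
  homology isomorphism between connective $p$-local spectra is an
  equivalence. This proves existence, and it shows that $c$ is a
  connective cover.

  For uniqueness, let $h$ be an $E_1$ self map of~$Q$ which induces the
  identity of~$B_*$. It induces a self map $\tilde h$ of~$\tilde\cA_Q$
  which reduces to the identity of~$\cA_\cW$. Then $\iota\tilde h$ is
  another lift, and so it is homotopic to~$\iota$. Hence $ch\simeq c$
  as $E_1$ maps. Since $c$ is a connective cover, $h$ is homotopic to
  the identity.
\end{proof}

\subsection{Commutativity}

Passing to the opposite multiplication is a symmetry of the realization
problem. It has order two, and $p$ is odd.

\begin{theorem}\label{thm:commutative}
  The multiplication on $\eo_{p-1}$ is homotopy commutative.
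\end{theorem}

\begin{proof}
  As $B_*$ is commutative, $\eo^{\mathrm{op}}$ is a realization as
  well. Theorem~\ref{thm:uniqueness} gives an $E_1$ equivalence
  $g\colon\eo\to\eo^{\mathrm{op}}$ which induces the identity of~$B_*$,
  and it shows that $g^{\mathrm{op}}g$ is homotopic to the identity.
  For the underlying self map~$g$ of the spectrum~$\eo$, this means
  $(g+1)(g-1)=0$. The map $g+1$ induces multiplication by~$2$
  on~$B_*$, so it is an equivalence. Hence $g\simeq1$. Thus the
  identity of~$\eo$ carries the multiplication to its opposite, up to
  homotopy.
\end{proof}

\subsection{Finiteness}

Following Mahowald and Rezk~\cite{MR}, a bounded below $p$-complete
spectrum has {\it fp-type}~$h$ if its smash product with a finite
complex of type $h+1$ has finitely many non-zero homotopy groups, all
of them finite, and $h$ is minimal with this property. They show that
the mod~$p$ cohomology of such a spectrum is finitely presented over
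the Steenrod algebra.

\begin{corollary}\label{cor:fp}
  The spectrum $\eo_{p-1}$ has fp-type $p-1$.
\end{corollary}

\begin{proof}
  By Proposition~\ref{prop:strata}, the elements $p,v_1,\dots,v_n$
  vanish on $\Spec\bar A$ only at the origin of the special fiber. As
  $\bar A$ is regular of dimension $n+1$, they form a regular sequence
  on~$\bar A$, and by flat descent also on~$B_*$. For $h\leqslant n$,
  choose a finite complex~$F$ with $\BP_*F=\BP_*/J$, where
  $J=(p^{i_0},v_1^{i_1},\dots,v_h^{i_h})$, see~\cite{HS}. Then
  $X\otimes F$ has type $h+1$. The Adams-Novikov $E_2$ term of
  $\eo\otimes X\otimes F$ is the cohomology of $\O/J$ on~$\cW_1$, which
  is $\bar A/J$ on the zero line. This is finite if and only if $h=n$.
\end{proof}

\subsection{Examples: the primes three and five}

For $p=3$, the stack~$\cW$ is the stack of cubic curves over~$\ZZ_3$,
and it is the stack associated with the complex bordism of
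$\mathrm{tmf}$, see~\cite{mathew}. By Theorem~\ref{thm:uniqueness},
$\eo_2$ is equivalent to $\mathrm{tmf}^\wedge_3$ as an $E_1$ ring
spectrum. For $p=5$, Theorem~\ref{thm:existence} shows that the
cohomology computed in~\cite{hill} is the Adams-Novikov $E_2$ term of a
homotopy commutative $E_1$ ring spectrum~$\eo_4$ which maps
to~$\EO_4$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{thebibliography}{BMS19}

\bibitem[BH11]{BH} M. Behrens, M.J. Hopkins. Higher real K-theories and
  topological automorphic forms. J. Topol. 4 (2011) 39--72.

\bibitem[BL10]{BL} M. Behrens, T. Lawson. Topological automorphic
  forms. Mem. Amer. Math. Soc. 204 (2010), no. 958.

\bibitem[BMS19]{BMS} B. Bhatt, M. Morrow, P. Scholze. Topological
  Hochschild homology and integral $p$-adic Hodge theory. Publ. Math.
  IH\'ES 129 (2019) 199--310.

\bibitem[Car26]{carrick} C. Carrick. On the Adams spectral sequence of
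  $eo_2(C_4)$. arXiv:2611.16531.

\bibitem[GH04]{GH} P.G. Goerss, M.J. Hopkins. Moduli spaces of
  commutative ring spectra. Structured Ring Spectra, 151--200.
  Cambridge University Press, 2004.

\bibitem[GM00]{GM} V. Gorbounov, M. Mahowald. Formal completion of the
  Jacobians of plane curves and higher real K-theories. J. Pure Appl.
  Algebra 145 (2000) 293--308.

\bibitem[Gre21]{gregoric} R. Gregoric. Moduli stack of oriented formal
  groups and periodic complex bordism. Preprint, 2021.

\bibitem[HMS17]{HMS} D. Heard, A. Mathew, V. Stojanoska. Picard groups
  of higher real K-theory spectra at height $p-1$. Compos. Math. 153
  (2017) 1820--1854.

\bibitem[Hew95]{hewett} T. Hewett. Finite subgroups of division
  algebras over local fields. J. Algebra 173 (1995) 518--548.

\bibitem[Hil08]{hill} M.A. Hill. The 5-local homotopy of $eo_4$.
  Algebr. Geom. Topol. 8 (2008) 1741--1761.

\bibitem[HS98]{HS} M.J. Hopkins, J.H. Smith. Nilpotence and stable
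  homotopy theory II. Ann. of Math. 148 (1998) 1--49.

\bibitem[LT66]{LT} J. Lubin, J. Tate. Formal moduli for one-parameter
  formal Lie groups. Bull. Soc. Math. France 94 (1966) 49--59.

\bibitem[Lur17]{HA} J. Lurie. Higher Algebra. 2017.

\bibitem[Lur18]{SAG} J. Lurie. Spectral Algebraic Geometry. 2018.

\bibitem[MR99]{MR} M. Mahowald, C. Rezk. Brown-Comenetz duality and the
  Adams spectral sequence. Amer. J. Math. 121 (1999) 1153--1177.

\bibitem[Mat16]{mathew} A. Mathew. The homology of tmf. Homology
  Homotopy Appl. 18 (2016) 1--29.

\bibitem[Mes72]{messing} W. Messing. The crystals associated to
  Barsotti-Tate groups. Lecture Notes in Math. 264. Springer, 1972.

\bibitem[Nav10]{nave} L.S. Nave. The Smith-Toda complex $V((p+1)/2)$
  does not exist. Ann. of Math. 171 (2010) 491--509.

\bibitem[Pst21]{pstragowski} P. Pstr\c agowski. Chromatic homotopy
  theory is algebraic when $p>n^2+n+1$. Adv. Math. 391 (2021).

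\bibitem[PV22]{PV} P. Pstr\c agowski, P. VanKoughnett. Abstract
  Goerss-Hopkins theory. Adv. Math. 395 (2022).

\bibitem[Rav86]{ravenel} D.C. Ravenel. Complex cobordism and stable
  homotopy groups of spheres. Academic Press, 1986.

\bibitem[Rez98]{rezk} C. Rezk. Notes on the Hopkins-Miller theorem.
  Contemp. Math. 220 (1998) 313--366.

\bibitem[Rob89]{robinson} A. Robinson. Obstruction theory and the
  strict associativity of Morava K-theories. Advances in homotopy
  theory, 143--152. Cambridge University Press, 1989.

\bibitem[Szy09]{szymik} M. Szymik. Brave new local moduli for ordinary
  K3 surfaces. arXiv preprint, August 2009.

\end{thebibliography}
\end{document}
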